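\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist{leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sample}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Optimal exponents in the distal regularity lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

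\begin{abstract}
A hypergraph definable in a distal structure has a partition into polynomially many parts such that almost all tuples of parts are homogeneous. We find the optimal exponent in o-minimal expansions of groups: in dimension $d$, error $\varepsilon$ is achieved with $\varepsilon^{-d-o(1)}$ parts, defined by a formula that does not depend on $\varepsilon$. This follows from a cutting lemma with exponent $d$. In an arbitrary distal structure we prove the density version of the strong Erd\H{o}s--Hajnal property, and Zarankiewicz bounds, with exponents given by the VC-density. The same argument gives the Szemer\'edi--Trotter bound with exponent $4/3+o(1)$ over every valued field with finite residue field.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{hypergraph} on a set $V$ will be any relation $R\subseteq V^k$; symmetry is not required. A box $A_1\times\dots\times A_k$ is \emph{$R$-homogeneous} if it lies inside $R$ or misses $R$. Given a probability measure $\mu$ on $V$, the \emph{defect} of a finite partition $\CP$ of $V$ is the sum of $\mu(P_1)\cdots\mu(P_k)$ over all tuples of parts whose product is not $R$-homogeneous. Logarithms are binary.

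Alon et al.\ \cite{APPRS} showed that semialgebraic graphs of bounded complexity contain homogeneous pairs of linear size. This is the \emph{strong Erd\H{o}s--Hajnal property}. Partitions of small defect for semialgebraic hypergraphs were obtained in \cite{FGLNP}, and with polynomial bounds in \cite{FPS}. Chernikov and Starchenko extended all of this to distal structures, a class that includes the o-minimal structures and the $p$-adic fields.

\begin{thm}[{\cite[Theorem 5.8]{CS}}]\label{thm:CS}
Let $R$ be a hypergraph on $M^d$ definable in a distal structure $\CM$. There is $c=c(R)$ such that, for every generically stable measure on $M^d$ and every $\varepsilon>0$, some definable partition with $O(\varepsilon^{-c})$ parts has defect at most $\varepsilon$.
\end{thm}

For finite semialgebraic hypergraphs the right exponent is known. Tidor and Yu \cite{TY} proved that $O(\varepsilon^{-d})$ parts suffice, and Rubin \cite{Rubin} independently obtained $\varepsilon^{-d-o(1)}$. Both use polynomial partitioning. That method needs B\'ezout-type bounds, which fail in general o-minimal structures \cite{BLN}. There the available tool has been the cutting lemma of Chernikov, Galvin and Starchenko \cite{CGS}. Its exponent is $d$ for $d\le2$, but for larger $d$ the best known value in o-minimal expansions of groups is $2d-2$, due to Anderson \cite{And}.

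We prove that the exponent is $d$ in every dimension. For $r\ge4$ put
\[
\Lambda(r)=2^{\sqrt{\log r\,\log\log r}}=r^{o(1)}.
\]

\begin{thm}\label{thm:intro-reg}
Let $\CM$ be an o-minimal expansion of an ordered group and $R$ a definable hypergraph on $M^d$. There are a constant $C$ and a formula $\psi(x;z)$ with the following property. For every generically stable measure on $M^d$ and every $0<\varepsilon\le1/4$, there is a partition of $M^d$ with defect at most $\varepsilon$ into at most $\varepsilon^{-d}\Lambda(1/\varepsilon)^C$ sets of the form $\psi(M,c)$.
\end{thm}

The exponent cannot be lowered in any such structure (Example~\ref{ex:reg}). Moreover, one formula defines the parts for all $\varepsilon$, whereas in \cite{CS,TY} the complexity of the parts grows as $\varepsilon\to0$. The theorem comes from the following cutting lemma. We say that $S$ \emph{crosses} $A$ if $A\cap S$ and $A\setminus S$ are both nonempty.

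\begin{thm}\label{thm:cut}
Let $\CM$ be an o-minimal expansion of an ordered group and $\phi(x;y)$ a formula with $|x|=d$. There are a constant $C$ and a formula $\psi(x;z)$ with the following property. For every generically stable measure $\nu$ on $M^{|y|}$ and every $r\ge4$, there is a partition of $M^d$ into at most $r^d\Lambda(r)^C$ sets $A$ of the form $\psi(M,c)$, each satisfying
\[
\nu(\{b:\phi(M,b)\text{ crosses }A\})\le 1/r .
\]
\end{thm}

\begin{rem}
In particular, the arrangement of $n$ sets from a definable family can be refined into $n^{d+o(1)}$ cells of bounded complexity (Corollary~\ref{cor:cells}). Anderson \cite{And} conjectured this exponent for distal cell decompositions. We obtain it for \emph{weakly definable} decompositions in the sense of \cite{CGS}; the conjecture as stated also asks that the cells be selected by a local rule. For semialgebraic sets and $d\ge4$, the best bound for the vertical decomposition is $n^{2d-4+o(1)}$ \cite{CEGS,Koltun,AES}, and iterated polynomial partitions give about $n^{d+\eta}$ cells with degrees depending on $\eta$ \cite{AAEZ}. Our decomposition is not the vertical one.
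\end{rem}

The first half of the proof works in every distal structure. It shows that the other results of this kind are governed by the VC-density $\vc(n)$ of the structure in $n$ variables (Section~\ref{sec:vc}), with no reference to the size of cell decompositions. The next theorem is a quantitative form of \cite[Proposition 4.1]{CS}, the density version of the strong Erd\H{o}s--Hajnal property.

\begin{thm}\label{thm:density}
Let $\CM$ be distal, $R(x,y)$ a definable relation and $d=\vc(|x|)<\infty$. There are formulas $\psi_1,\psi_2$ and, for each $\eta>0$, a constant $\kappa>0$ with the following property. Let $\mu$ be a Keisler measure on $M^{|x|}$, let $\nu$ be a generically stable measure on $M^{|y|}$, and suppose that $R$ has measure at least $\alpha>0$ for a product measure of $\mu$ and $\nu$. Then there are sets $A,B$, defined by instances of $\psi_1,\psi_2$, with
\[
A\times B\subseteq R,\qquad \mu(A)\ge\kappa\alpha^{d+\eta},\qquad \nu(B)\ge\kappa\alpha^{1+\eta}.
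\]
\end{thm}

These exponents were known for semialgebraic graphs \cite{TY}, where they are already optimal (Example~\ref{ex:density}).

\begin{thm}\label{thm:zar}
Let $\CM$ be distal and $R(x,y)$ a definable relation. Let $d\ge\vc(|x|)$ and $e\ge\vc(|y|)$ be real numbers with $de>1$. If $|P|=m$, $|Q|=n$ and $R\cap(P\times Q)$ contains no $K_{u,u}$, then for every $\eta>0$
\begin{equation}\label{eq:zar}
|R\cap(P\times Q)|=O_{u,\eta}\Bigl(m^{\frac{e(d-1)}{de-1}+\eta}\,n^{\frac{d(e-1)}{de-1}+\eta}+m+n\Bigr).
\end{equation}
\end{thm}

In an o-minimal structure we may take $d=|x|$ and $e=|y|$, which gives the exponents of the semialgebraic theorem of Fox et al.\ \cite{FPSSZ}. This was known when one side is planar \cite{BR,CGS}; in higher dimensions the bounds of \cite{CGS,And} have $2|x|-2$ in place of $d$. Over $\mathbb Q_p$ the value $3|x|-2$ from \cite{And} becomes $2|x|-1$. See \cite{Tong} for the general relation between regularity and Zarankiewicz bounds.

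Our proof of Theorem~\ref{thm:zar} needs only the local form of distality introduced by Bays and Martin \cite{BM}. This has the following consequence.

\begin{cor}\label{cor:ST}
Let $K$ be a valued field with finite residue field, such as $\FF_q(t)$ or $\FF_q((t))$. For every $\eta>0$, any $m$ points and $n$ lines in $K^2$ have $O_{K,\eta}((mn)^{2/3+\eta}+m+n)$ incidences.
\end{cor}

A power saving over the trivial bound was proved in \cite{BM}, and Tartarotti \cite{Tar} obtained $O(m^{8/9}n^{5/9}+m+n)$. See also Lewko \cite{Lewko} for arbitrary fields, where the size of the characteristic necessarily enters.

The paper is organized as follows. Section~\ref{sec:prelim} collects the facts we quote. In Section~\ref{sec:chain} we group the given sets by a crude decomposition of their parameter space, and approximate the groups at all dyadic scales. The grouping is related to the test sets of Matou\v{s}ek \cite{MatPT}. The approximation is the classical chaining argument, as used in discrepancy theory \cite{MatD}. Iterating this step gives Theorems~\ref{thm:density} and~\ref{thm:zar} in Section~\ref{sec:density}. To obtain a single partition, the scales must be run simultaneously. In Section~\ref{sec:cut} we do this with an o-minimal counting result that takes the place of B\'ezout's theorem. Section~\ref{sec:reg} deduces the regularity lemma, and Section~\ref{sec:opt} gives lower bounds and states what remains open.

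\section{Preliminaries}\label{sec:prelim}

\subsection{Model theoretic notation}

We follow the notation of \cite{CS}, and all structures are infinite. A \emph{definable family} on $M^n$ consists of all sets $\theta(M,c)$, where $\theta$ ranges over a fixed finite list of formulas and $c$ over all tuples of parameters. As usual, the list can be coded by one formula. A member is \emph{over} $K\subseteq M$ if $c$ is a tuple from $K$. The \emph{atoms} of a finite collection of sets are the classes of points that agree on every set of the collection.

Constants depend on the structure and on the formulas involved. They never depend on parameters, which can always be absorbed into the variable $y$.

\subsection{VC-dimension and VC-density}\label{sec:vc}

A structure is NIP if every definable family has finite VC-dimension.

\begin{fact}[\cite{HW}]\label{fac:net}
Given a family of VC-dimension at most $v$ on a finite probability space and $r\ge2$, some set of $O_v(r\log r)$ points meets every member of measure greater than $1/r$.
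\end{fact}

Let $\vc(n)$ be the infimum of all $d$ such that, in every definable family on $M^n$, any $N$ members have $O(N^d)$ atoms. Always $\vc(n)\ge n$.

\begin{fact}\label{fac:vc}
We have $\vc(n)=n$ in weakly o-minimal theories and $\vc(n)\le2n-1$ in $\mathbb Q_p$ \cite{ADHMS}. Algebraically closed nontrivially valued fields are NIP with $\vc(n)=n$ \cite{BP}.
\end{fact}

The next fact is \cite[Theorem 2.1]{FPSSZ}, applied to a definable relation.

\begin{fact}\label{fac:KST}
If $e>\vc(|y|)$ and $R\cap(P\times Q)$ contains no $K_{u,u}$, then it has $O_{u,e}(|P||Q|^{1-1/e}+|Q|)$ elements.
\end{fact}

\subsection{Distality}

\begin{defn}
An infinite set $K\subseteq M$ is \emph{distal in $\CM$} if for every formula $\phi(x;y)$ there is a formula $\psi(x;z)$ with the following property. For each finite $K_0\subseteq K$ with $|K_0|\ge2$, every point of $K^{|x|}$ lies in a set $\psi(M,c)$ over $K_0$ that is not crossed by any set $\phi(M,b)$ over $K_0$.
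\end{defn}

A distal structure is NIP, and $M$ is then distal in $\CM$; see \cite{ChSi} and \cite[Section 2.3]{CS}.

\begin{fact}[\cite{BM}]\label{fac:BM}
An infinite valued field with finite residue field is distal in its algebraically closed valued extensions.
\end{fact}

\begin{fact}\label{fac:crude}
Let $\CM$ be NIP, $K$ distal in $\CM$, and $\CS$ a definable family on $M^n$. There are a definable family $\CC$ and a constant $c$ such that the following hold.
\begin{enumerate}
\item Given $N\ge1$ members of $\CS$ over $K$, the set $K^n$ is covered by at most $(2N)^c$ members of $\CC$ over $K$, crossed by none of them.
\item Given a finitely supported probability measure on the members of $\CS$ over $K$ and $r\ge2$, the set $K^n$ is covered by at most $r^c$ members of $\CC$ over $K$, each crossed with probability at most $1/r$.
\end{enumerate}
The covering sets use only the parameters of the given sets and two elements of $K$ fixed in advance.
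\end{fact}

Part (1) is the definition, applied to the $O(N)$ parameters involved. Part (2) follows by applying (1) to a net from Fact~\ref{fac:net}, as in \cite[Claim 3.5]{CS}.

\subsection{O-minimality}

O-minimal structures are distal. We use the following standard properties; see \cite{vdD}.

\begin{fact}\label{fac:omin}
Let $\CM$ be an o-minimal expansion of an ordered group.
\begin{enumerate}
\item If $V\ne\emptyset$ is definable, then $\dim(\cl(V)\setminus V)<\dim V$. If $g\colon V\to M$ is definable, then $\dim g^{-1}(e)<\dim V$ for all but finitely many $e$.
\item The members of a definable family have boundedly many definably connected components.
\item In Fact~\ref{fac:crude}(1), with $K=M$, the cover can be taken to be a partition.
\end{enumerate}
\end{fact}

Part (3) is cylindrical decomposition, by induction on $n$. For each given set, the boundary points of its fibres over $M^{n-1}$ are the values of boundedly many uniformly definable partial functions. Apply the inductive hypothesis to the $O(N^2)$ conditions saying where these functions are defined, how two of them compare, and which points and intervals of a fibre belong to the set. Over each resulting part, take the graphs and the bands between consecutive graphs. Each of these is determined by the part and at most two functions.

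\subsection{Keisler measures}

A \emph{Keisler measure} is a finitely additive probability measure on the definable sets. Examples of generically stable ones are finitely supported measures and, in o-minimal expansions of the real field, Lebesgue measure on a cube. We need two of their properties, both recalled in \cite[Section 2.4]{CS}.

\begin{fact}\label{fac:measure}
Let $\CM$ be distal, $\nu$ a generically stable measure on $M^{|y|}$, and $\delta>0$.
\begin{enumerate}
\item For every definable family, some finitely supported probability measure differs from $\nu$ by less than $\delta$ on all its members.
\item For every definable $R(x,y)$ there are a finite definable partition $(X_i)$ of $M^{|x|}$ and definable sets $U_i\subseteq V_i$ such that $\nu(V_i\setminus U_i)<\delta$ and $U_i\subseteq R(a,M)\subseteq V_i$ for all $a\in X_i$.
\end{enumerate}
\end{fact}

\section{Chaining in distal structures}\label{sec:chain}

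In this section $\CM$ is NIP and $K$ is distal in $\CM$. We fix a formula $\phi(x;y)$ and put $X=K^{|x|}$. Atoms are taken inside $X$.

The following proposition underlies all our results. Its point is that $2^\lambda$ sets, up to a small factor, reduce the measure of the undecided parameters by a factor of $2^\lambda$. The scale $\lambda$ at which this happens depends on the point and the parameter, but it stays within a bounded multiple of a prescribed scale $h$.

\begin{prop}\label{prop:chain}
There are a definable family $\CZ$ on $M^{|x|}$ and an integer $c\ge1$ with the following property. Let $\nu$ be a finite measure on a finite set $B\subseteq K^{|y|}$, and let $h\ge1$ be an integer. Then there are collections $\CF_h\subseteq\dots\subseteq\CF_{ch}$ of members of $\CZ$, and sets $D_\lambda(x)\subseteq B$ for $x\in X$ and $h\le\lambda\le ch$, such that:
\begin{enumerate}
\item $|\CF_\lambda|=O(h2^\lambda)$;
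\item $D_\lambda(x)$ depends only on the atom of $\CF_\lambda$ containing $x$, and
\[
\nu(D_\lambda(x))\le2^{1-\lambda}\nu(B);
\]
\item if $b\in B\setminus\bigcup_\lambda D_\lambda(x)$, then $\phi(M,b)$ does not cross the atom of $\CF_{ch}$ containing $x$.
\end{enumerate}
\end{prop}

\begin{proof}
The case $\nu(B)=0$ is trivial, so assume $\nu(B)=1$. By Fact~\ref{fac:crude}(2), cover $X$ by $2^{O(h)}$ sets $\Delta$ from a fixed definable family, each crossed by $\phi(M,b)$ with probability at most $2^{-h}$. For each $\Delta$ consider the two subsets of $M^{|y|}$ given by
\begin{equation}\label{eq:dual}
\{b:\Delta\subseteq\phi(M,b)\},\qquad\{b:\Delta\cap\phi(M,b)=\emptyset\}.
\end{equation}
By Fact~\ref{fac:crude}(1), we can cover $B$ by sets $Y_1,\dots,Y_m$ from a fixed definable family, none crossed by any set in \eqref{eq:dual}. Here $m\le2^{ch}$ for an integer $c$ depending only on $\phi$. After discarding superfluous $Y_i$, partition $B$ into nonempty blocks $B_i\subseteq Y_i$. Put
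\[
Z_i^+=\bigcap_{b\in Y_i}\phi(M,b),\qquad Z_i^-=\bigcap_{b\in Y_i}\neg\phi(M,b).
\]
These are disjoint sets from a definable family $\CZ$ depending only on $\phi$. Give $x$ the label $\ell_i(x)=\pm$ if $x\in Z_i^\pm$, and $\ell_i(x)=*$ otherwise.

\begin{claim}\label{cl:star}
For every $x\in X$, the blocks $B_i$ with $\ell_i(x)=*$ have total measure at most $2^{-h}$.
\end{claim}

\begin{proof}
Choose $\Delta\ni x$. Suppose that $\phi(M,b)$ does not cross $\Delta$ for some $b\in B_i$. Then $b$, and hence all of $Y_i$, lies in one of the two sets \eqref{eq:dual}, so $\ell_i(x)\neq*$. Thus blocks labelled $*$ consist of parameters whose sets cross $\Delta$.
\end{proof}

Give the index $i$ weight $\nu(B_i)$. By NIP, the sets $\{i:\ell_i(x)\ne\ell_i(x')\}$, for $x,x'\in X$, form a family of bounded VC-dimension. Apply Fact~\ref{fac:net} with $r=2^\lambda$ for each $\lambda$ and take successive unions. This gives index sets
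\[
I_h\subseteq\dots\subseteq I_{ch}=\{1,\dots,m\},\qquad |I_\lambda|=O(h2^\lambda),
\]
such that two points with the same labels on $I_\lambda$ have different labels on a set of weight at most $2^{-\lambda}$. Let $\CF_\lambda=\{Z_i^+,Z_i^-:i\in I_\lambda\}$, so that (1) holds.

Choose a representative in each atom of each $\CF_\lambda$, and write $x_\lambda$ for the representative of the atom containing $x$. Set
\[
D_h(x)=\bigcup_{\ell_i(x_h)=*}B_i,\qquad
D_\lambda(x)=\bigcup_{\ell_i(x_\lambda)\ne\ell_i(x_{\lambda-1})}B_i\quad(\lambda>h).
\]
For $\lambda=h$, property (2) is Claim~\ref{cl:star}. For $\lambda>h$ it holds because $x_\lambda$ and $x_{\lambda-1}$ lie in the same atom of $\CF_{\lambda-1}$.

Finally, suppose that $b\in B_i$ lies in no $D_\lambda(x)$. Then $\ell_i(x_{ch})=\dots=\ell_i(x_h)\ne*$. Since $i\in I_{ch}$, the atom of $\CF_{ch}$ containing $x$ lies inside $Z_i^+$ or inside $Z_i^-$. This gives (3).
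\end{proof}

\section{Density version and incidence bounds}\label{sec:density}

We keep the setting of Section~\ref{sec:chain}, and first treat the different scales separately.

\begin{prop}\label{prop:rect}
Let $d>\vc(|x|)$ and $\eta>0$. There is $C\ge1$ such that, for every probability measure $\nu$ on a finite set $B\subseteq K^{|y|}$ and every $r\ge1$, the set $X\times B$ is a finite union of rectangles $A_j\times B_j$ with the following properties.
\begin{enumerate}
\item Each rectangle is $\phi$-homogeneous or has $\nu(B_j)\le1/r$.
\item Each $x\in X$ belongs to $A_j$ for at most $Cr^\eta$ indices $j$.
\item $\sum_j\nu(B_j)\le Cr^{d-1}$.
\item Each $A_j$ is an atom of at most $C\log(2r)$ members of $\CZ$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $d'$ with $\vc(|x|)<d'<d$, and a large constant $h$. We build a tree of rectangles with root $X\times B$. A node $A\times B'$ with $\nu(B')\le1/r$ is a leaf, and is put in the cover. Any other node is \emph{split} by applying Proposition~\ref{prop:chain} to $B'$. Its children are the rectangles $(A\cap A')\times D_\lambda(x)$, where $h\le\lambda\le ch$ and $A'\ni x$ is an atom of $\CF_\lambda$ meeting $A$. For each atom $A'$ of $\CF_{ch}$, the part of $(A\cap A')\times B'$ not covered by the children is a union of two homogeneous rectangles, by Proposition~\ref{prop:chain}(3). We put these in the cover as well.

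Measures drop by a factor of at least $2^{h-1}$ from a node to a child. So the tree has depth at most $1+\log r/(h-1)$, and (1) and (4) hold. When a node is split, a given $x$ lies in the first factor of at most $ch+2$ of the new rectangles. This gives (2) if $h$ is large enough.

The collection $\CF_\lambda$ has $O((h2^\lambda)^{d'})$ atoms. Summing over the children $A''\times B''$ of a split node, we get
\[
\sum\nu(B'')^d\le\sum_{\lambda\ge h}O\bigl((h2^\lambda)^{d'}\bigr)\,2^{(1-\lambda)d}\,\nu(B')^d\le\tfrac12\nu(B')^d,
\]
again for large $h$. Hence the sum of $\nu(B')^d$ over all nodes is at most $2$. Split nodes have $\nu(B')>1/r$, so the sum of $\nu(B')$ over them is at most $2r^{d-1}$. Each split node contributes boundedly many rectangles to the cover, all with second factor inside $B'$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Take $K=M$, and let $\phi$ define $R$. Let $\CC$ be given by Fact~\ref{fac:crude}(1) for the family $\CZ$. We will find $A\in\CC$ and take $B=A^*$, where $A^*=\{b:A\subseteq R(M,b)\}$. This determines $\psi_1$ and $\psi_2$.

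Fix a small $\eta_0>0$, and let $C$ be given by Proposition~\ref{prop:rect} for $d_0=d+\eta_0$ and $\eta_0$. Define $r$ by $Cr^{\eta_0-1}=\alpha/4$, and put $\delta=\min\{\alpha/8,1/(2r)\}$. Take $X_i,U_i,V_i$ from Fact~\ref{fac:measure}(2). Then take a finitely supported $\nu'$ that is within $\delta$ of $\nu$ on all the $U_i$ and on all $A^*$ with $A\in\CC$. We have
\[
\alpha\le\sum_i\mu(X_i)\nu(V_i)\le\sum_i\mu(X_i)\nu'(U_i)+2\delta\le(\mu\times\nu')(R)+\alpha/4 .
\]

Apply Proposition~\ref{prop:rect} to $\nu'$. By (2), the rectangles with $\nu'(B_j)\le1/r$ have total measure at most $Cr^{\eta_0-1}=\alpha/4$. By (3), so do those with $\mu(A_j)\le r^{\eta_0-d_0}$. Hence some rectangle that meets $R$ has $\nu'(B_j)>1/r$ and $\mu(A_j)>r^{-d_0}$. By (1) it is contained in $R$.

By (4) and Fact~\ref{fac:crude}(1), $A_j$ is a union of $O((\log r)^{O(1)})$ members of $\CC$. Let $A$ be one of largest measure. Then $A^*\supseteq B_j$, so $\nu(A^*)\ge1/(2r)$. Since $r=(4C/\alpha)^{1/(1-\eta_0)}$, both required bounds hold when $\eta_0$ is small enough.
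\end{proof}

We prove Theorem~\ref{thm:zar} in a slightly more general form.

\begin{thm}\label{thm:zar-rel}
The bound \eqref{eq:zar} holds whenever $\CM$ is NIP, $K$ is distal in $\CM$, the relation $R$ is over $K$, and $P\subseteq K^{|x|}$, $Q\subseteq K^{|y|}$.
\end{thm}

\begin{proof}
The exponents are continuous in $d$ and $e$, so we may assume that $d>\vc(|x|)$ and $e>\vc(|y|)$. If $n\ge m^e$ or $m\ge n^d$, then Fact~\ref{fac:KST} or its transpose gives $O(m+n)$. Otherwise put $r=(m^e/n)^{1/(de-1)}$, so that $1\le r\le n$.

Apply Proposition~\ref{prop:rect} to the uniform measure on $Q$, and let $P_j=P\cap A_j$. Then $\sum|P_j|=O(r^\eta m)$ and $\sum|B_j|=O(r^{d-1}n)$. A homogeneous rectangle $P_j\times B_j$ has at most $u(|P_j|+|B_j|)$ edges. Any other has $O(|P_j|(n/r)^{1-1/e}+|B_j|)$ edges by Fact~\ref{fac:KST}. The total is therefore
\[
O\bigl(r^\eta m(n/r)^{1-1/e}+r^{d-1}n\bigr).
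\]
By the choice of $r$,
\[
m(n/r)^{1-1/e}=r^{d-1}n=m^{\frac{e(d-1)}{de-1}}n^{\frac{d(e-1)}{de-1}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ST}]
We may assume that $K$ is infinite, so its valuation is nontrivial. Let $\CM$ be an algebraically closed valued extension of $K$. By Facts~\ref{fac:vc} and~\ref{fac:BM}, Theorem~\ref{thm:zar-rel} applies with $d=e=u=2$ to the relation $x_2=y_1x_1+y_2$. Vertical lines add at most $m$ incidences.
\end{proof}

\section{Cuttings in o-minimal structures}\label{sec:cut}

From now on $\CM$ is an o-minimal expansion of an ordered group.

\subsection{Cascades}

In Proposition~\ref{prop:rect} a point belongs to many of the sets $A_j$. To get a partition we must overlay all of them, and VC-density alone gives no useful bound for the overlay. The following notion describes what has to be counted.

\begin{defn}
Let $\CZ$ be a definable family on $M^d$, let $1\le h\le T$ be integers, and let $L\ge1$. A \emph{$(T,h,L)$-cascade} over $\CZ$ consists of
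\begin{itemize}
\item finite partitions $\CP_0=\{M^d\},\CP_1,\dots,\CP_T$ of $M^d$, and
\item for all $s,t$ with $s+h\le t\le T$ and all $A\in\CP_s$, a collection $\CF_{s,t}(A)$ of at most $L2^{t-s}$ members of $\CZ$,
\end{itemize}
subject to the following rule. Write $P_t(x)$ for the part of $\CP_t$ containing $x$. For $t\ge1$, the set $P_t(x)$ consists of those points of $P_{t-1}(x)$ that agree with $x$ on every member of $\bigcup_s\CF_{s,t}(P_s(x))$.
\end{defn}

Thus $\CF_{s,t}(A)$ is chosen at time $s$, with knowledge of the part $A$, and is used at time $t$. The time intervals may overlap freely. Nevertheless a cascade has about as many parts as a single arrangement of $2^T$ sets.

\begin{prop}\label{prop:count}
For every definable family $\CZ$ on $M^d$ there is $C$ such that every $(T,h,L)$-cascade over $\CZ$ satisfies
\[
|\CP_T|\le2^{dT}(CLT^2)^{dT/h}.
\]
\end{prop}

\begin{proof}
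Choose a set $Q$ containing one point from each part of $\CP_T$. We will assign to each $x\in Q$ a short code from which $P_T(x)$ can be recovered. The first two steps, perturbation and passage to components of intersections, are the usual ones for counting sign conditions; compare \cite{Basu}.

\medskip\noindent\textbf{Step 1: general position.}
For $Z\in\CZ$ put $Z_0=Z$ and $Z_{j+1}=\cl(Z_j)\setminus Z_j$. By Fact~\ref{fac:omin}(1), $Z_{d+1}=\emptyset$. Since $Z_j=\cl(Z_j)\setminus Z_{j+1}$, membership in $Z$ is determined by membership in the closed sets $\cl(Z_0),\dots,\cl(Z_d)$.

A \emph{wall} is a tuple $w=(s,t,A,Z,j)$ with $A\in\CP_s$, $Z\in\CF_{s,t}(A)$ and $Z_j\ne\emptyset$. We say that $w$ is \emph{born} at $s$ and \emph{due} at $t$, and has \emph{length} $t-s$. Define a continuous function
\[
f_w(p)=\inf_{q\in Z_j}\|p-q\|-e_w ,
\]
where $\|\cdot\|$ is the maximum norm and $e_w>0$. Take $e_w$ so small that, for $x\in Q$, we have $f_w(x)<0$ if $x\in\cl(Z_j)$ and $f_w(x)>0$ otherwise.

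For a set $I$ of walls let $V(I)$ be the common zero set of the $f_w$ with $w\in I$, and let $V(\emptyset)=M^d$. There are infinitely many admissible values for each $e_w$. Choosing them one at a time and using Fact~\ref{fac:omin}(1), we can ensure that $\dim V(I)\le d-|I|$ for all $I$. In particular $|I|\le d$ whenever $V(I)\ne\emptyset$. The $f_w$ are uniformly definable, so each $V(I)$ has at most $C_0=C_0(\CZ)$ definably connected components. Fix an ordering of the walls and a numbering of the components of each $V(I)$.

\medskip\noindent\textbf{Step 2: moving to a component.}
Fix $x\in Q$. Let $G_t$ be the set of walls $(s,t',P_s(x),Z,j)$ with $t'\le t$. Call a point $p$ \emph{correct} for a wall $w$ if $f_w(p)$ is nonzero and has the sign of $f_w(x)$.

\begin{claim}\label{cl:slide}
Suppose that some point of $V(I')$ is correct for all $w\in G_t\setminus I'$. Then there are a set $I$ with $I'\subseteq I\subseteq I'\cup G_t$ and a component $\Gamma$ of $V(I)$ such that every point of $\Gamma$ is correct for all $w\in G_t\setminus I$.
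\end{claim}

\begin{proof}
Take $I$ maximal between $I'$ and $I'\cup G_t$ such that some $p\in V(I)$ is correct for all $w\in G_t\setminus I$. Let $\Gamma$ be the component containing $p$, and let $U$ be the set of points of $\Gamma$ that are correct for all these walls. Then $U$ is definable, nonempty and open in $\Gamma$. Suppose that $q\in\Gamma\cap\cl(U)\setminus U$. For every $w\in G_t\setminus I$, either $q$ is correct or $f_w(q)=0$, and the latter occurs. Adding to $I$ the walls of $G_t$ that vanish at $q$ contradicts maximality. So $U$ is also closed in $\Gamma$, and $U=\Gamma$.
\end{proof}

\medskip\noindent\textbf{Step 3: going backwards in time.}
For $t=T,T-1,\dots,0$ we construct a set $I_t\subseteq G_T$ of walls born before $t$, and a component $\Gamma_t$ of $V(I_t)$, such that
\begin{equation}\label{eq:correct}
\text{every point of $\Gamma_t$ is correct for all $w\in G_t\setminus I_t$.}
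\end{equation}
For $t=T$, apply Claim~\ref{cl:slide} to $I'=\emptyset$ and the point $x$. Now suppose that $I_{t+1}$ and $\Gamma_{t+1}$ are given. If no member of $I_{t+1}$ is born at $t$, keep the same set and the same component. Otherwise let $I'$ be $I_{t+1}$ without its members born at $t$. These members do not belong to $G_t$, so any point of $\Gamma_{t+1}$ satisfies the hypothesis of Claim~\ref{cl:slide}. Let the claim provide $I_t$ and $\Gamma_t$. At the end, $I_0=\emptyset$ and $\Gamma_0=M^d$.

Let $J=\bigcup_tI_t$, and let $w\in J$ be born at $s$ and due at $t'$. In this construction $w$ is first added at some time $t\ge t'$, and it is removed only on passing from time $s+1$ to time $s$. Thus $w\in I_t$ whenever $s<t\le t'$. Since $|I_t|\le d$ for all $t$, we obtain the key inequality
\begin{equation}\label{eq:length}
\sum_{w\in J}\operatorname{length}(w)\le\sum_{t=1}^T|I_t|\le dT .
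\end{equation}
In particular $|J|\le dT/h$.

\medskip\noindent\textbf{Step 4: the code.}
The code of $x$ is a list with one entry for each $w\in J$. If $w$ is born at $s$ and due at $t$, its entry records:
\begin{itemize}
\item the times $s$ and $t$, and the sign of $f_w(x)$;
\item the position of $w$ among the at most $(d+1)L2^{t-s}$ walls of the form $(s,t,P_s(x),Z,j)$;
\item the positions in $I_s$ of the members of $I_s\cap I_{s+1}$, and the number of the component $\Gamma_{s+1}$.
\end{itemize}

The code determines $P_t(x)$, $I_t$ and $\Gamma_t$, by induction on $t$. Indeed, suppose these are known up to time $t$. If no entry has birth time $t$, then $I_{t+1}=I_t$ and $\Gamma_{t+1}=\Gamma_t$. Otherwise the entries with birth time $t$, read using $P_t(x)$, give $I_{t+1}$ and $\Gamma_{t+1}$. The set $G_{t+1}$ is known because its members are born by time $t$. For $w\in G_{t+1}$, the sign of $f_w(x)$ is recorded in the code if $w\in I_{t+1}$, and is the sign of $f_w$ on $\Gamma_{t+1}$ otherwise, by \eqref{eq:correct}. These signs and $P_t(x)$ determine $P_{t+1}(x)$.

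Hence distinct points of $Q$ have distinct codes. By \eqref{eq:length}, there are at most
\[
2^{dT}\bigl(T^2\cdot2\cdot(d+1)L\cdot2^dC_0\bigr)^m
\]
codes with $m$ entries. Summing over $m\le dT/h$ gives the proposition.
\end{proof}

\begin{rem}\label{rem:overlay}
Given $k$ cascades with parameters $(T,h,L)$, their common refinements at times $0,\dots,T$ form a $(T,h,kL)$-cascade over the union of the $k$ families. To a part of the common refinement we attach the union of the collections attached to the $k$ parts containing it.
\end{rem}

\subsection{The cutting lemma}

For an integer $T\ge2$ put $h=\lceil\sqrt{T\log T}\rceil$, so that $\log T\le h\le T$. With this choice, Proposition~\ref{prop:count} says that a $(T,h,O(h))$-cascade has
\begin{equation}\label{eq:parts}
|\CP_T|\le2^{dT+O(h)}.
\end{equation}

\begin{prop}\label{prop:cascade}
For every $\phi(x;y)$ with $|x|=d$ there are a definable family $\CZ$, a formula $\psi(x;z)$ and a constant $C$ with the following property. For every finitely supported probability measure $\nu$ on $M^{|y|}$ and every $T\ge2$, there is a $(T,h,Ch)$-cascade over $\CZ$ such that each $A\in\CP_T$
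\begin{enumerate}
\item is crossed by $\phi(M,b)$ with $\nu$-probability at most $2^{Ch-T}$, and
\item has a partition into at most $2^{Ch}$ sets of the form $\psi(M,c)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\CZ$ and $c$ from Proposition~\ref{prop:chain}, with $K=M$. Along with the cascade we construct sets of parameters $B_t(x)$ depending only on $P_t(x)$. Let $B_0(x)$ be the support of $\nu$.

Once $\CP_s$ and the sets $B_s(x)$ are defined, apply Proposition~\ref{prop:chain} to $\nu$ restricted to $B_s(x)$, once for each part $P_s(x)$. For $h\le t-s\le ch$ and $t\le T$, let $\CF_{s,t}(P_s(x))$ be the resulting collection $\CF_{t-s}$, and let $D_{s,t}(x)$ be the resulting set $D_{t-s}(x)$. For $t-s>ch$ the collection is empty. For $t\ge1$, the partition $\CP_t$ is dictated by the definition of a cascade, and we put
\[
B_t(x)=\bigcup_{s\,:\,h\le t-s\le ch}D_{s,t}(x).
\]
By Proposition~\ref{prop:chain}(2), this set depends only on $P_t(x)$, and
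\[
\nu(B_t(x))\le\sum_{s\,:\,h\le t-s\le ch}2^{1-(t-s)}\,\nu(B_s(x)).
\]
The sum has at most $ch$ terms, so induction on $t$ gives
\begin{equation}\label{eq:mass}
\nu(B_t(x))\le2^{-t}(2ch)^{t/h}.
\end{equation}

Suppose that $b\in B_0(x)$ and that $\phi(M,b)$ crosses $P_T(x)$. Let $s\le T$ be the last time at which $b\in B_s(x)$. Then $b$ lies in no $D_{s,t}(x)$. If $s+ch\le T$, then $P_T(x)$ lies in an atom of $\CF_{s,s+ch}(P_s(x))$, which contradicts Proposition~\ref{prop:chain}(3). So $s>T-ch$. By \eqref{eq:mass}, the set of such $b$ has measure at most
\[
\sum_{T-ch<s\le T}2^{-s}(2ch)^{T/h}\le2^{ch-T}(2ch)^{T/h}=2^{O(h)-T}.
\]
This proves (1).

The part $P_T(x)$ is an atom of $\bigcup_{s,t}\CF_{s,t}(P_s(x))$, and this union has only $O(T^2h2^{ch})=2^{O(h)}$ members. Applying Fact~\ref{fac:omin}(3) to them gives (2), with $\psi$ depending only on $\CZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
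Take $\psi$ and $C$ from Proposition~\ref{prop:cascade}. By Fact~\ref{fac:measure}(1), choose a finitely supported $\nu'$ that is within $1/(2r)$ of $\nu$ on all the sets $\{b:\phi(M,b)\text{ crosses }\psi(M,c)\}$. Let $T\ge2$ be least with $2^{Ch-T}\le1/(2r)$. Then
\begin{equation}\label{eq:T}
h=O(\log\Lambda(r)),\qquad T=\log r+O(\log\Lambda(r)).
\end{equation}
Apply Proposition~\ref{prop:cascade} to $\nu'$, and subdivide the parts of $\CP_T$ as in (2). By \eqref{eq:parts} and \eqref{eq:T}, this gives at most $r^d\Lambda(r)^{O(1)}$ sets.
\end{proof}

\begin{cor}\label{cor:cells}
For every $\phi(x;y)$ with $|x|=d$ there is $\psi(x;z)$ with the following property. For every $B\subseteq M^{|y|}$ of size $n\ge2$, the space $M^d$ has a partition into $n^{d+o(1)}$ sets $\psi(M,c)$, none crossed by any $\phi(M,b)$ with $b\in B$. The entries of $c$ can be taken among the coordinates of members of $B$.
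\end{cor}

\begin{proof}
Run the last proof with $\nu'$ uniform on $B$ and $r=2n$. The parameters of the sets involved come only from applications of Facts~\ref{fac:crude} and~\ref{fac:omin}(3), and we may choose the two fixed elements there among the coordinates of $B$. The thresholds $e_w$ were used only for counting.
\end{proof}

\section{Regularity lemma for o-minimal hypergraphs}\label{sec:reg}

Theorem~\ref{thm:intro-reg} is the case $\mu_1=\dots=\mu_k$ of the following.

\begin{thm}\label{thm:reg}
Let $R(x_1,\dots,x_k)$ be definable, with $|x_i|=d$ for all $i$. There are a constant $C$ and a formula $\psi(x;z)$, depending only on the formula defining $R$, with the following property. For all generically stable measures $\mu_1,\dots,\mu_k$ on $M^d$ and all $0<\varepsilon\le1/4$, there is a partition $\CP$ of $M^d$ into at most $\varepsilon^{-d}\Lambda(1/\varepsilon)^C$ sets $\psi(M,c)$ such that
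\[
\sum\mu_1(P_1)\cdots\mu_k(P_k)\le\varepsilon ,
\]
where the sum is over the tuples of parts whose product is not $R$-homogeneous.
\end{thm}

\begin{proof}
We treat the coordinates one at a time, as in \cite{FPS}. Suppose that formulas $\psi_1,\dots,\psi_{i-1}$ have been chosen. Given sets $Q_j=\psi_j(M,c_j)$ for $j<i$ and points $a_j$ for $j>i$, consider
\begin{equation}\label{eq:slice}
\{a\in M^d:Q_1\times\dots\times Q_{i-1}\times\{a\}\times\{a_{i+1}\}\times\dots\times\{a_k\}\subseteq R\},
\end{equation}
and the analogous set for the complement of $R$. All these sets are instances of one formula $\phi_i$. Let $\psi_i$ be given for $\phi_i$ by Proposition~\ref{prop:cascade}. Let $\psi$ be the conjunction of the $\psi_i$, with separate parameters. Let $C'$ be the largest of the $k$ constants from that proposition, and take $T\ge2$ least with $2^{C'h-T}\le\varepsilon/(4k)$.

Assume first that the $\mu_i$ are finitely supported, and choose $a_1,\dots,a_k$ independently with laws $\mu_1,\dots,\mu_k$. Suppose that partitions $\CQ_j$ into instances of $\psi_j$ have been constructed for $j<i$, and let $Q_j$ be the part containing $a_j$. Choosing one of the two sets associated with \eqref{eq:slice} by a fair coin gives a random instance of $\phi_i$, independent of $a_i$. Apply Proposition~\ref{prop:cascade} to its law, and let $\CQ_i$ be the partition obtained by subdividing as in (2). Then, with probability at least $1-\varepsilon/(2k)$, neither of the two sets crosses the part $Q_i$ containing $a_i$.

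Put $H_i=Q_1\times\dots\times Q_i\times\{a_{i+1}\}\times\dots\times\{a_k\}$. The box $H_0$ is a point, so it is homogeneous. If $H_{i-1}$ is homogeneous and $H_i$ is not, then one of the two sets crosses $Q_i$. Hence $H_k$ is homogeneous with probability at least $1-\varepsilon/2$. The common refinement $\CP$ of $\CQ_1,\dots,\CQ_k$ therefore satisfies the required inequality with $\varepsilon/2$, and its parts are instances of $\psi$.

By Remark~\ref{rem:overlay} and \eqref{eq:parts}, the common refinement of the $k$ cascades has at most $2^{dT+O(h)}$ parts at time $T$. Each of them contains at most $2^{kC'h}$ parts of $\CP$. As in \eqref{eq:T}, it follows that $|\CP|\le N$, where $N=\varepsilon^{-d}\Lambda(1/\varepsilon)^C$ for a suitable $C$.

Neither $N$ nor $\psi$ depends on the measures. For general $\mu_i$, choose finitely supported $\mu_i'$ within $\varepsilon/(2kN)$ of $\mu_i$ on all instances of $\psi$, and construct $\CP$ for these. Then $\sum_{P\in\CP}|\mu_i(P)-\mu_i'(P)|\le\varepsilon/(2k)$ for each $i$. So passing from the $\mu_i'$ to the $\mu_i$ changes the sum in the statement by at most $\varepsilon/2$.
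\end{proof}

\begin{rem}
If the variables have different lengths $d_i$, the same proof gives separate partitions $\CQ_i$ of $M^{d_i}$ with $\varepsilon^{-d_i-o(1)}$ parts. So for every $\eta>0$, $(d_1+\eta,\dots,d_k+\eta)$ is a distal regularity tuple for $R$ in the sense of \cite{Tong}.
\end{rem}

\section{Optimality}\label{sec:opt}

The following standard constructions show that our exponents cannot be improved; compare \cite{TY}.

\begin{sample}\label{ex:reg}
Identify a chain in $M$ with $\{1,\dots,n\}$, where $n$ is even, and let $\mu$ be uniform on $\{1,\dots,n\}^d$. Let $R(x,y)$ say that $x_i<y_i$ for an odd number of indices $i$.

A set $P$ of measure $p>0$ has measure at least $2^{-d}p$ in one of the $2^d$ subcubes of side $n/2$. It therefore contains points $x,x'$ for which the numbers $\delta_i=|x_i-x_i'|/n$ are all at most $1/2$, and $\max_i\delta_i\ge p^{1/d}/2-1/n$. A random $y$ distinguishes $x$ from $x'$ with probability
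\[
\tfrac12\Bigl(1-\prod_i(1-2\delta_i)\Bigr)\ge\max_i\delta_i .
\]
By convexity, a partition with $N$ parts has defect at least $N^{-1/d}/2-1/n$. So for $n\ge1/\varepsilon$, defect at most $\varepsilon$ requires $N\ge(4\varepsilon)^{-d}$. Likewise the partition in Theorem~\ref{thm:cut} needs at least $(r/4)^d$ parts when $n\ge r$.
\end{sample}

\begin{sample}\label{ex:density}
In the real field, take $x$ uniform in $[0,1]^d$ and $y=(v,t)$ uniform in $[0,1]^d\times[-1,d+1]$. For $0<\beta\le1$, the relation $|\langle v,x\rangle-t|\le\beta$ has density $\alpha=2\beta/(d+2)$. Suppose that it contains $A\times B$, with $A\ne\emptyset$. Then $\nu(B)\le\alpha$. If $A$ has two points at distance $\delta$ in the maximum norm, then $\nu(B)\le4\alpha\beta/\delta$. So $\nu(B)\ge\kappa\alpha^{1+\eta}$ forces $\mu(A)=O(\alpha^{d(1-\eta)})$, and both exponents in Theorem~\ref{thm:density} are optimal.
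\end{sample}

\begin{sample}
Let $V_j\subseteq\FF_q(t)$ be the set of polynomials of degree less than $j$. The $q^{3j}$ points of $V_j\times V_{2j}$ and the $q^{3j}$ lines with slope in $V_j$ and intercept in $V_{2j}$ have $q^{4j}$ incidences. So the exponent $2/3$ in Corollary~\ref{cor:ST} is optimal.
\end{sample}

Two questions are left open. First, we do not know whether the factor $\Lambda^C$ can be removed from Theorems~\ref{thm:intro-reg} and~\ref{thm:cut}. Second, we do not know whether Theorem~\ref{thm:CS} holds for every $c>\vc(d)$ in all distal structures, in particular in $\mathbb Q_p$. For the number of parts, the missing ingredient is an analogue of Proposition~\ref{prop:count}, whose proof uses general position and connectedness.

\end{document}
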